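\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local embedding of weakly pseudoconvex CR manifolds]{Local embedding of weakly pseudoconvex CR manifolds and a maximum principle for the non-embeddable set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth pseudoconvex CR manifold of dimension $2n-1$, $n\geq3$. When $X$ contains no complex hypersurface, we prove that the set of points where $X$ is not locally embeddable obeys the local maximum principle of a complex analytic set of dimension $n-2$. The number $n-2$ is sharp. We also prove that $X$ is locally embeddable at every point of finite $(n-2)$-type. In particular, five dimensional pseudoconvex CR manifolds of finite type are locally embeddable in $\C^3$.
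\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A basic problem of CR geometry is to decide whether an abstract CR manifold $X$ of dimension $2n-1$ is locally a real hypersurface of $\C^n$. Suppose first that $X$ is strongly pseudoconvex. Nirenberg \cite{Ni} found counterexamples of dimension three. The answer is positive for compact $X$ of dimension at least five, by Boutet de Monvel \cite{BdM}. Without compactness it is positive in dimension at least nine by Kuranishi \cite{Ku}, and in dimension seven by Akahori \cite{Ak}; see also Webster \cite{We} and Gong-Webster \cite{GW}. These local proofs stop short of dimension five, where the homotopy formula used by Webster does not exist \cite{NR}.

Less is known when the Levi form degenerates. Catlin \cite{C94} extended the CR structure to a complex structure on one side of $X$ when the Levi form has three positive eigenvalues. Together with \cite{C88}, this embeds a pseudoconvex $X$ near the points where the Levi form has rank at least three. Cho \cite{Ch} treated pseudoconvex manifolds of finite type and dimension at least seven whose Levi form has at most one degenerate eigenvalue. These theorems do not apply in dimension five, nor at a point where the Levi form vanishes. Some hypothesis is needed in every dimension, since the product of Nirenberg's example with $\C^{n-2}$ is pseudoconvex. This leads to

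\begin{question}\label{q}
Let $X$ be weakly pseudoconvex of dimension at least five. Where can $X$ fail to be locally embeddable? Can it fail at a point of finite type, or at an isolated point?
\end{question}

We show that the product example is typical. If $X$ contains no complex hypersurface, its non-embeddable points form a set with the maximum principle of an $(n-2)$-dimensional complex variety (Theorem~\ref{max}). Such a set has no isolated points. Moreover, points of finite type are always embeddable (Theorem~\ref{type}). No assumption is made on the rank of the Levi form.

The method has a parallel in an idea of Hsiao-Li \cite[Lemma 2.11, Theorem 2.4]{HL}. For a transversal CR $S^1$-action, they identify the $m$-th Fourier component of the Kohn Laplacian with a $\ddbar$-Laplacian with weight $2m\varphi$. By scaling, they show that its low energy $(0,q)$-forms live asymptotically where the Levi form has index $q$. We have no group action, but we can build such a sequence of weighted Laplacians on an almost complex collar of $X$, with a weight that never has index two. The Nijenhuis tensor is a $(0,2)$-form, so at frequency $\lambda$ it can be removed up to an error concentrated near the free edge of the collar. This error is small for a frequency $\lambda'>\lambda$, and we iterate. No homotopy formula and no estimate in degree three is needed.

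The plan of correcting the Nijenhuis tensor on a collar is Catlin's \cite{C94}. We also use Carleman weights as in Andreotti-Vesentini \cite{AV}, the exhaustion functions of Diederich-Forn\ae ss \cite{DF} and Agmon's decay argument \cite{Ag}. Sets with a local maximum property were studied by S{\l}odkowski \cite{Sl}. A related rigidity, for compactly supported deformations of $2$-pseudoconcave quadrics, is due to Brinkschulte-Hill \cite{BH}.

\subsection{Set up and terminology}
Throughout, $(X,T^{1,0}X)$ is a $C^\infty$ CR manifold of dimension $2n-1$, $n\geq3$, with $T^{1,0}X$ of rank $n-1$. It need not be compact. We assume that $X$ is pseudoconvex: near each point there is a nowhere vanishing real $1$-form $\omega_0$ annihilating $T^{1,0}X$ for which the Levi form $\mathcal L(U,\ov V)=\frac1{2i}\langle[U,\ov V],\omega_0\rangle$ is positive semidefinite. We call $X$ \emph{minimal} if it contains no germ of a complex hypersurface, that is, of a submanifold with complexified tangent bundle $T^{1,0}X\oplus T^{0,1}X$.

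We say that $X$ is \emph{embeddable at $p$} if near $p$ there are $n$ smooth CR functions with linearly independent differentials. The points where this fails form a closed set $\Sigma$.

Let $\mathcal N_x\subset T^{1,0}_xX$ be the null space of $\mathcal L_x$. If $U,V$ are sections of $T^{1,0}X$ with values in $\mathcal N_x$ at $x$, then $[U,\ov V](x)\in T_x^{1,0}X\oplus T_x^{0,1}X$. For a smooth real function $\psi$, the formula
\begin{equation}\label{hess}
H(\psi)(U,\ov V)=U\ov V\psi-[U,\ov V]^{0,1}\psi
\end{equation}
therefore defines a Hermitian form on $\mathcal N_x$.

\begin{definition}
The function $\psi$ is \emph{$q$-convex} at $x$ if $H(\psi)$ has at most $q-1$ non-positive eigenvalues on $\mathcal N_x$. A point $p$ is a \emph{$q$-peak point} if it has arbitrarily small open neighborhoods $V$ carrying a $q$-convex function $\psi$ such that $\psi(p)>0$ and $\{x\in V:\psi(x)\geq0\}$ is compact.
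\end{definition}

Near any $p$ there are \emph{approximate embeddings}. These are maps $\Phi$ to $\C^n$ whose components have independent differentials and are CR to infinite order at $p$.

\begin{definition}
We say that $X$ has \emph{finite $q$-type} at $p$ if, for some approximate embedding $\Phi$, the hypersurface $\Phi(X)$ has finite $q$-type at $\Phi(p)$ in the sense of Catlin \cite{C87}. For $q=1$ this is \emph{finite type} in the sense of D'Angelo \cite{DA}: complex curves have bounded order of contact.
\end{definition}

The next lemma is proved in the appendix.

\begin{lemma}\label{peaklemma}
A point of finite $q$-type is a $q$-peak point.
\end{lemma}

\subsection{Canonical local coordinates}\label{coord}
Let $\zeta$ be the coordinates of $\C^n$. By a \emph{$q$-form} we mean a sum $u=\sum_{|I|=q}d\ov\zeta^I\otimes u_I$, where the $u_I$ are vector fields in the span of the $\partial/\partial\zeta_k$. Put $[u,u']=\sum d\ov\zeta^I\wedge d\ov\zeta^{I'}\otimes[u_I,u'_{I'}]$. A small $1$-form $\mu$ defines an almost complex structure $J_\mu$, whose $(0,1)$-vectors are spanned by $\ov L_i=\partial/\partial\ov\zeta_i+\mu_i$. Set
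\[
F(\mu)=\ddbar\mu+\tfrac12[\mu,\mu]=\sum_{i<k}d\ov\zeta_i\wedge d\ov\zeta_k\otimes[\ov L_i,\ov L_k],\qquad D_\mu=\ddbar+[\mu,\cdot\,].
\]
Then $J_\mu$ is integrable if and only if $F(\mu)=0$. We have the standard identities
\begin{equation}\label{KS}
F(\mu+v)=F(\mu)+D_\mu v+\tfrac12[v,v],\qquad D_\mu F(\mu)=0,\qquad D_\mu^2=[F(\mu),\cdot\,].
\end{equation}

Fix $p\in X$. Take coordinates $x=(z,t)\in\C^{n-1}\times\mathbb R$ centered at $p$ such that the $\partial/\partial\ov z_k$ span $T_p^{0,1}X$. Then $T^{0,1}X$ has a frame
\[
\ov U_k=\frac\partial{\partial\ov z_k}+\sum_{l<n}A_k^l\frac\partial{\partial z_l}+A_k^n\frac\partial{\partial t},\qquad A_k^l(0)=0,\quad 1\leq k\leq n-1,
\]
and these fields commute. Put $\zeta=(z,t+iy)$ and identify $X$ with $\{y=0\}$. A function is \emph{flat} if it vanishes to infinite order on $X$. By Borel's lemma, each smooth $u$ on $X$ has an \emph{almost analytic} extension $\tilde u$, meaning that $\partial\tilde u/\partial\ov\zeta_n$ is flat. The Taylor series of $\tilde u$ at a point of $X$ is determined by that of $u$.

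Let $\mu_*=\sum\tilde A_k^l\,d\ov\zeta_k\otimes\partial/\partial\zeta_l$. On $X$ we have $\ov U_k=\ov L_k+A_k^n\ov L_n$, so $J_{\mu_*}$ induces the given CR structure. The coefficients of $F(\mu_*)$ are almost analytic and vanish on $X$. Hence they are flat. A \emph{formal collar} is a smooth $1$-form $\mu_0$, defined near $X$ in $\{y\geq0\}$, such that $\mu_0-\mu_*$ is flat.

For any almost complex structure, \eqref{hess} defines the complex Hessian $H(u)=\partial\ddbar u$ of a real function $u$. For a formal collar, its restriction to $\mathcal N_x$ is the form $H(u|_X)$ defined above. The restriction of $H(y)$ to $T^{1,0}X$ is a non-zero multiple of $\mathcal L$. Changing the sign of $t$ if necessary, we assume $-H(y)\geq0$ there. Then for all $(1,0)$-vectors $U$ near $X$,
\begin{equation}\label{psc}
-H(y)(U,\ov U)\geq-C|U||Uy|-C|y||U|^2.
\end{equation}
We fix $0<R<\frac12$ so small that, on $\{|\zeta|\leq2R\}$, the form $\mu_*$ is defined and small and $H(|\zeta|^2)>0$.

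Extend a function $\psi$ on $X$ independently of $y$. By splitting $T_x^{1,0}X$ into $\mathcal N_x$ and a complement, we see that
\begin{equation}\label{two}
\begin{gathered}
\psi\text{ is $(n-2)$-convex at $x$ if and only if, for large $A$,}\\
H(\psi-Ay)\text{ has at least two positive eigenvalues on }T_x^{1,0}X.
\end{gathered}
\end{equation}
In particular, $(n-2)$-convexity is an open condition on $x$ and on the $2$-jet of $\psi$.

Minimality is used only in the following lemma, which is also proved in the appendix.

\begin{lemma}\label{glue}
Let $X$ be minimal and let $E\subset X\cap\{|x|\leq R\}$ be a compact set disjoint from $\Sigma$. Then there is a formal collar $\mu_0$ with $F(\mu_0)=0$ in a neighborhood of $E$ in $\{y\geq0\}$.
\end{lemma}

We will use Catlin's Newlander-Nirenberg theorem with boundary, which needs no type condition.

\begin{theorem}[\cite{C88}]\label{NN}
Let $J$ be an integrable almost complex structure on a $2n$-dimensional manifold with boundary, smooth up to the boundary. If the boundary is pseudoconvex near a point, then near that point there are $n$ holomorphic functions, smooth up to the boundary, with independent differentials.
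\end{theorem}

\subsection{Hermitian geometry of the collar}\label{herm}
We work with the following data.
\begin{enumerate}
\item[(A1)] $\psi$ is an $(n-2)$-convex function on an open subset $V$ of the coordinate patch of $X$, and $K=\{x\in V:|x|\leq R,\ \psi(x)\geq0\}$ is compact.
\item[(A2)] $\mu_0$ is a formal collar, and $F_0=F(\mu_0)$ vanishes near the possibly empty set $E=K\cap\{|x|=R\}$.
\end{enumerate}
Hessians now refer to $J_{\mu_0}$. Extend $\psi$ as $\psi-Ay+A'y^2$ with $A'\gg A\gg1$. By \eqref{two}, its Hessian has at least three positive eigenvalues near $K$. Multiplying by a positive constant, we assume $\psi\leq\frac14$ near $K$.

There is a Hermitian metric $g_0$ near $K$ such that
\begin{equation}\label{g0}
H(\psi)\leq g_0,\quad\text{and any $n-2$ eigenvalues of $H(\psi)$ have sum at least }\tfrac12.
\end{equation}
Indeed, regard $H(\psi)$ as a matrix in the frame $L_i$, and let $\delta>0$ be a lower bound for its three largest eigenvalues. Choose a smooth $\vartheta>0$ on $\mathbb R$ with $\vartheta(u)\geq u$ everywhere, $\vartheta(u)=u$ for $u\geq\delta$ and $\vartheta(u)\geq2n|u|$ for $u\leq0$. With respect to $g_0=\vartheta(H(\psi))$, all eigenvalues lie in $[-\frac1{2n},1]$ and at least three equal $1$.

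Put $S_1=-\log y+A''|\zeta|^2$. By \eqref{psc}, for $A''$ large we have $H(S_1)(U,\ov U)\geq\frac12y^{-2}|Uy|^2+|U|^2$ near $K$. So $H(S_1)\geq2\gamma|\partial S_1|^2$ for some $0<\gamma\leq\frac12$. On $\{y>0,|\zeta|<R\}$ define
\[
\varphi=-e^{-\gamma S_1},\qquad S=S_1-\log(R^2-|\zeta|^2),\qquad\rho=e^{-S}.
\]
Direct differentiation gives
\begin{equation}\label{DF}
H(\varphi)\geq|\varphi|^{-1}|\partial\varphi|^2,\qquad H(S)\geq\gamma|\partial S|^2.
\end{equation}
The function $\rho$ is smooth up to the boundary and $\rho\leq\min(y,R-|\zeta|)$.

Fix a small neighborhood $\mathcal U$ of $K$ in $\C^n$ on whose closure all this holds, with $\ov{\mathcal U}\cap X\subset V$. For a large parameter $B$ put
\[
f=\psi+B\varphi,\qquad W(c)=\{\zeta\in\mathcal U:y>0,\ |\zeta|<R,\ f>c\},\quad c\geq0.
\]
On $W(0)$ we have $B|\varphi|<\frac14$. So as $B\to\infty$, the set $W(0)$ enters any given neighborhood of $K$, and $\sup_{W(0)}\rho\to0$. We take $B$ so large that $W(0)\Subset\mathcal U$. Then the sets $W(0)\cap\{f\geq c,S\leq b\}$, $c>0$, are compact.

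\emph{From now on, constants do not depend on $B$ unless we say otherwise.} By (A2), $R-|\zeta|$ is bounded below on $W(0)\cap\operatorname{supp}F_0$. Hence on $W(0)$, for all $\alpha$ and $m$,
\begin{equation}\label{flat}
|\partial^\alpha F_0|\leq C_{\alpha,m}\rho^m.
\end{equation}

For $\lambda\geq1$, a \emph{weight of frequency $\lambda$} is a function
\begin{equation}\label{weight}
a=\text{const}+\lambda f+NS+\sum_i\log(1+t_i/\rho),
\end{equation}
where $1\leq N\leq\lambda$, $0<t_i<1$ and the sum has at most $\lambda$ terms. We associate with it the metric
\[
g=g_0+H(B\varphi+\lambda^{-1}S).
\]
On $W(0)$, with constants independent of $\lambda$ and $a$, we have for $|\alpha|\geq1$
\begin{equation}\label{bounds}
\begin{gathered}
|\partial^\alpha f|+|\partial^\alpha S|+\lambda^{-1}|\partial^\alpha a|+\rho^2|\partial^\alpha g|\leq C_\alpha\rho^{-|\alpha|},\\
g_0\leq g\leq C\rho^{-2}g_0,\qquad|df|_g\leq C,\qquad|dS|_g\leq C\sqrt\lambda.
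\end{gathered}
\end{equation}
The last two bounds come from \eqref{DF} and $B|\varphi|<\frac14$.

We regard $g$ as a matrix in the frame $L_i$, and use the same matrix for every $J_\mu$ close to $J_{\mu_0}$. Since $d\ov\zeta_i(\ov L_k)=\delta_{ik}$, a $q$-form is an $n$-tuple of $(0,q)$-forms for $J_\mu$. This defines $|u|_g$, which does not depend on $\mu$. With $dv$ the Lebesgue measure, set
\[
\norm u^2=\int|u|_g^2\,e^{2a}\det g\,dv,\qquad h=e^{-a}.
\]
Formal adjoints refer to this norm. We write $|u|$ for the Euclidean length. By \eqref{bounds},
\begin{equation}\label{sup}
|u|\leq\rho^nh\quad\text{implies}\quad\norm u\leq C.
\end{equation}

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $b\geq1$ put $\eta_b=\chi(S/b)$. Then $|d\eta_b|_g\leq C\sqrt\lambda/b$.

\subsection{The scaling technique}\label{scaling}
Let $\eps>0$ be small with $\eps\lambda\leq1$, and put $\ell=\eps\rho$. Near a point $\zeta$ we use the variable $\xi$ given by $\xi\mapsto\zeta+\ell(\zeta)\xi$. We write $|u|_s$ for the $C^s$ norm of $u$ in the variable $\xi$ on a ball centered at $0$. In a chain of estimates the radius may decrease from one inequality to the next, from $10$ down to $1$. On these balls $f$ varies by $O(\eps)$, while $h$ and $\rho^N$ vary by bounded factors.

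We write $P\lesssim P'$ for $P\leq C\rho^{-C}P'$. Here $C$ may depend on $s$, but not on $\zeta,\eps,\lambda,a$ or $B$. Powers of $\eps$ are always displayed.

Put $s_0=n+\frac92$. Choose $\theta\in C_0^\infty(\{|\xi|<1\})$ with integral $1$ and vanishing moments of orders $1,\dots,n+5$. Define
\[
\nu^\sharp(\zeta)=\int\nu(\zeta+\ell(\zeta)\xi)\,\theta(\xi)\,dv(\xi).
\]
In the scaled variable, the kernel of this operator is bounded with all its derivatives. The operator also reproduces polynomials of degree at most $n+5$. Subtracting a Taylor polynomial for the second inequality, we get
\begin{equation}\label{smooth}
|\nu^\sharp|_s\leq C_s|\nu|_0\quad\text{for all }s,\qquad|\nu-\nu^\sharp|_{s_0+1}\leq C\eps^{s_0+1}\norm\nu_{C^{s_0+1}}.
\end{equation}
Here $\norm\cdot_{C^s}$ is the unscaled norm on the same ball.

\begin{proposition}\label{schauder}
Let $\nu$ be a $1$-form with $|\nu|\leq\rho$. Put $D=D_{\mu_0+\nu^\sharp}$ and $\Box=DD^*+D^*D$. For $s>2$ with $s-\frac12\in\mathbb Z$ and all smooth forms $u,u'$,
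\begin{gather}
|Du|_{s-1}+|D^*u|_{s-1}\lesssim\eps^{-1}|u|_s,\label{first}\\
|u|_s\lesssim\eps^2|\Box u|_{s-2}+\eps^{-n}h\norm u,\label{ell}\\
|[u,u']|_{s-1}\lesssim\eps^{-1}\bigl(|u|_s|u'|_1+|u|_1|u'|_s\bigr).\label{bil}
\end{gather}
In \eqref{ell}, $\norm u$ is taken over the ball. The bound \eqref{bil} also holds for the formal adjoint of $[u,\cdot\,]$ applied to $u'$.
\end{proposition}

\begin{proof}
By \eqref{bounds}, \eqref{smooth} and $\eps\lambda\leq1$, the operators $\eps D$ and $\eps D^*$, written in $\xi$, have coefficients $\lesssim1$ in each $C^k$ norm. This gives \eqref{first}.

The operator $\eps^2\Box$ has a real scalar principal symbol, bounded below by a fixed multiple of the Euclidean one. After a linear change of variables, it is a small perturbation of the Laplacian on balls of radius $C^{-1}\rho^C$. Hence the interior Schauder estimate holds with a constant $\lesssim1$. The $L^2$ norm of $u$ in $\xi$ is $\lesssim\eps^{-n}h\norm u$, and \eqref{ell} follows.

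Finally, \eqref{bil} is the product inequality in H\"older spaces. The adjoint of $[u,\cdot\,]$ is again a bilinear operator of total order one. After multiplication by $\eps$, its coefficients in $\xi$ are $\lesssim1$ in each $C^k$ norm. So it satisfies the same bound.
\end{proof}

\section{Local embedding of pseudoconvex CR manifolds}
Our main technical result makes a formal collar integrable inside $K$, provided that it is integrable near $E$.

\begin{theorem}\label{tech}
Assume {\rm(A1)} and {\rm(A2)}. Let $x_0\in K$ with $|x_0|<R$ and $\psi(x_0)>0$. Then there is a smooth flat $1$-form $\nu$, defined near $x_0$ in $\{y\geq0\}$, with $F(\mu_0+\nu)=0$. Consequently $X$ is embeddable at $x_0$.
\end{theorem}

The last assertion follows from Theorem~\ref{NN}. Indeed, $J_{\mu_0+\nu}$ induces the given CR structure on $X$, and the side $\{y>0\}$ is pseudoconvex.

\subsection{Main results}

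\begin{theorem}[maximum principle]\label{max}
Let $X$ be a minimal pseudoconvex CR manifold of dimension $2n-1\geq5$, and let $\Sigma$ be the set of points where $X$ is not embeddable. If $\psi$ is $(n-2)$-convex at a point $p\in\Sigma$, then $\psi|_\Sigma$ does not have a local maximum at $p$.
\end{theorem}

\begin{proof}
Suppose that it does, and that $\psi(p)=0$. Use the coordinates of Section~\ref{coord}. Take $R$ so small that $\psi$ is $(n-2)$-convex near $\{|x|\leq R\}$ and $\psi\leq0$ on $\Sigma\cap\{|x|\leq R\}$. For small $\delta>0$, the function $\psi'=\psi+\delta(R^2-2|x|^2)$ satisfies (A1). It is positive at $p$ and negative on $\Sigma\cap\{|x|=R\}$. So the corresponding set $E$ is disjoint from $\Sigma$, and Lemma~\ref{glue} provides (A2). By Theorem~\ref{tech}, $p\notin\Sigma$, a contradiction.
\end{proof}

\begin{corollary}[removable sets]
Let $X$ be as in Theorem~\ref{max}. Let $Y\subset X$ be a closed submanifold with $\dim_\C(\mathcal N_x\cap\C T_xY)<n-2$ for all $x\in Y$; this holds, for example, if $\dim Y<2n-4$. If $X$ is embeddable at every point outside $Y$, then it is embeddable at every point. In particular, $\Sigma$ has no isolated points.
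\end{corollary}

\begin{proof}
Suppose $p\in\Sigma\subset Y$. Let $u_1,\dots,u_k$ be defining functions of $Y$ near $p$, and put $\psi=A\sum u_i^2-|x|^2$. For $U\in\mathcal N_p$ we have $H(\psi)(U,\ov U)\geq2A\sum|Uu_i|^2-C|U|^2$. Thus $\psi$ is $(n-2)$-convex at $p$ for large $A$. But $\psi|_Y$ has a local maximum at $p$, contrary to Theorem~\ref{max}. For the last assertion, apply this to a neighborhood of $p$ with $Y=\{p\}$.
\end{proof}

The next two theorems do not assume minimality.

\begin{theorem}[embedding at peak points]\label{peak}
A pseudoconvex CR manifold of dimension $2n-1\geq5$ is embeddable at every $(n-2)$-peak point.
\end{theorem}

\begin{proof}
Take $V\subset\{|x|<R\}$ in the definition of a peak point. Then $E=\emptyset$, and Theorem~\ref{tech} applies with $\mu_0=\mu_*$.
\end{proof}

Combining Theorem~\ref{peak} with Lemma~\ref{peaklemma}, we answer the finite type part of Question~\ref{q}.

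\begin{theorem}[embedding at points of finite type]\label{type}
Let $X$ be a pseudoconvex CR manifold of dimension $2n-1\geq5$. If $X$ has finite $q$-type at $p$ for some $q\leq n-2$, then $X$ is embeddable at $p$. In particular, every pseudoconvex CR manifold of finite type and dimension at least five is locally embeddable.
\end{theorem}

\begin{remark}
Near a point where the Levi form has rank at least two, every function is $(n-2)$-convex. So Theorem~\ref{peak} applies to all such points, of finite or infinite type. They include the strongly pseudoconvex points in dimension five.

The number $n-2$ cannot be raised in any of the three theorems. Let $X'$ be Nirenberg's strongly pseudoconvex three dimensional example \cite{Ni}, and let $X=X'\times\C^{n-2}$. Then $X$ is minimal, pseudoconvex and of finite $(n-1)$-type, and every function on it is $(n-1)$-convex. Restricting CR functions to slices shows that $\Sigma(X)=\Sigma(X')\times\C^{n-2}\neq\emptyset$. We do not know whether minimality can be dropped from Theorem~\ref{max}.
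\end{remark}

\subsection{The spectral gap in degree two}
We keep the notation of Section~\ref{herm}. The following estimate says that there are no low energy forms of degree two.

\begin{proposition}\label{gap}
There is $c_*>0$ such that the following holds for all sufficiently large $B$ and $\lambda$ and every weight of frequency $\lambda$. Let $W\subset W(0)$ be open and let $\mu$ be a smooth $1$-form on $W$ with $|\partial^\alpha(\mu-\mu_0)|\leq\rho^4$ for $|\alpha|\leq1$. Then every smooth $2$-form $u$ with compact support in $W$ satisfies
\[
c_*\lambda\norm u^2\leq\norm{D_\mu u}^2+\norm{D_\mu^*u}^2.
\]
\end{proposition}

\begin{proof}
We first estimate the curvature. The function $\log(1+t_ie^S)$ is convex and increasing in $S$. Hence
\[
\lambda^{-1}H(a)\geq H(\psi)+g-g_0=g-(g_0-H(\psi)).
\]
We have $g_0-H(\psi)\geq0$ and $g\geq g_0$. By the min-max principle, the ordered eigenvalues of $\lambda^{-1}H(a)$ with respect to $g$ are at least those of $H(\psi)$ with respect to $g_0$. By \eqref{bounds}, replacing $J_{\mu_0}$ with $J_\mu$ changes the matrix $H(a)$ by $O(\lambda\rho^2)$. Since $\rho$ is small, \eqref{g0} shows that the eigenvalues $\kappa_1,\dots,\kappa_n$ of the $J_\mu$-Hessian of $a$ satisfy
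\begin{equation}\label{kappa}
\sum_{k\notin I}\kappa_k\geq\lambda/4\quad\text{whenever }|I|=2.
\end{equation}

Next we bound the torsion. Let $\Theta_\mu$ be the fundamental form of $(g,J_\mu)$. For $\phi=B\varphi+\lambda^{-1}S$ and the structure $J_{\mu_0}$, the form $\partial\ddbar\phi$ differs from the exact form $d\ddbar\phi$ by terms bilinear in $F_0$ and $d\phi$. So $d\Theta_{\mu_0}$ is bounded, by \eqref{flat} and \eqref{bounds}. Also $d(\Theta_\mu-\Theta_{\mu_0})=O(\rho)$. As $g\geq g_0$, we get $|d\Theta_\mu|_g\leq C$. Since $F(\mu)=O(\rho^4)$, the Nijenhuis tensor of $J_\mu$ has bounded $g$-length as well.

Now let $\partial,\ddbar$ be the operators of $J_\mu$ on scalar forms. Let $\Lambda$ be contraction with $\Theta_\mu$, and put $\partial_a=e^{-2a}\partial e^{2a}$. For the moment, take norms and adjoints with $e^{2a}$ times the Riemannian volume. On an almost Hermitian manifold, the K\"ahler identities
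\[
\ddbar^*=-i[\Lambda,\partial_a],\qquad\partial_a^*=i[\Lambda,\ddbar]
\]
hold up to operators of order zero bounded by a dimensional constant times $|d\Theta_\mu|_g$; see \cite{CW}. Moreover, $\partial_a\ddbar+\ddbar\partial_a$ is multiplication by $-2\partial\ddbar a$, up to an operator of order zero that is quadratic in the Nijenhuis tensor. The Bochner-Kodaira-Nakano computation and the Cauchy-Schwarz inequality give, for a compactly supported $(0,2)$-form,
\[
2\norm{\ddbar u}^2+2\norm{\ddbar^*u}^2\geq\bigl([-2i\partial\ddbar a,\Lambda]u\,\big|\,u\bigr)-C\norm u^2.
\]
In a diagonalizing orthonormal frame, the integrand of the first term on the right is $2\sum_I\sum_{k\notin I}\kappa_k|u_I|^2$. By \eqref{kappa}, the right side is at least $(\lambda/2-C)\norm u^2$.

Finally, $D_\mu$ differs from $\ddbar$, acting on each of the $n$ components, by two operators of order zero. One is exterior multiplication by a bounded matrix of $1$-forms, and the other is linear in the Nijenhuis tensor. Both are bounded for $g$. The ratio of the Riemannian volume to $\det g\,dv$ is a smooth positive function of $\mu$. So the change of volume gives an equivalent norm and alters adjoints by bounded terms. All these errors are absorbed for large $\lambda$.
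\end{proof}

\subsection{Proof of Theorem~\ref{tech}}
Fix $0<c<\psi(x_0)$. We will choose large numbers $M$, $N$, $j_0$ and $B$, in this order. For $j\geq j_0$ put
\begin{gather*}
\lambda_j=j^{3/2},\qquad\eps_j=e^{-\sqrt j},\qquad c_j=c-j^{-1/4},\qquad W_j=W(c_j),\\
a_j=j+\lambda_j(f-c_j)+NS+\sum_{j_0\leq i<j}\log(1+t_i/\rho),\qquad h_j=e^{-a_j}.
\end{gather*}
The numbers $t_i\in(0,1)$ are chosen inductively. Then $a_j$ is a weight of frequency $\lambda_j$, and $h_j\leq e^{-j}\rho^N$ on $W_j$. Let $\norm\cdot_j$ be the corresponding norm on $W_j$. Let $B_j(\zeta)$ be the ball with center $\zeta$ and radius $\eps_j\rho(\zeta)$.

We construct smooth $1$-forms $v_j$ on $W_j$, each vanishing where $S$ is sufficiently large. Put $\nu_j=-\sum_{j_0\leq i<j}v_i$ and $F_j=F(\mu_0+\nu_j)$. We require, for all $\zeta\in W_j$,
\begin{align}
&\norm{F_j}_j\leq1,\tag{H1}\\
&|F_j|_{s_0}\leq\rho^{-M}\eps_j^{-n-3}h_j\quad\text{on }B_j(\zeta),\tag{H2}\\
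&\norm{v_i}_{C^{s_0+1}(B_j(\zeta))}\leq e^{-i/2}\rho^{N/2}\quad\text{for }j_0\leq i<j.\tag{H3}
\end{align}
Once $M,N,j_0$ are fixed, these conditions hold for $j=j_0$ if $B$ is large. This follows from \eqref{flat}, since $\sup_{W(0)}\rho\to0$.

Assume that they hold for $j$. We drop the index $j$ from $\lambda,\eps,h,\nu,F$ and $\norm\cdot$. Put
\[
W^k=W(c_j+k/\lambda),\qquad\tau=\lambda_{j+1}-\lambda_j\leq2\sqrt j.
\]
For $j_0$ large, $W_{j+1}\subset W^3$, and a ball of radius $10\ell$ centered in $W^{k+1}$ lies in $W^k$. Since $\lambda_{j+1}(c_{j+1}-c_j)\geq\frac14j^{1/4}$ and $f\leq\frac14$,
\begin{equation}\label{change}
a_{j+1}-a_j\leq1+\tau(f-c_j)-\tfrac14j^{1/4}+\log(1+t_j/\rho),\qquad e^{\tau(f-c_j)}\leq\eps^{-1/2}.
\end{equation}
In particular $h\lesssim\eps^{-1/2}h_{j+1}$, whatever the choice of $t_j$.

\medskip\noindent\textbf{Step 1. The linear equation.}
Put $\delta=\nu-\nu^\sharp$, $D=D_{\mu_0+\nu^\sharp}$ and $F^\sharp=F(\mu_0+\nu^\sharp)$. By (H3), $\norm\nu_{C^{s_0+1}}\leq\rho^{N/2}$. So $\nu^\sharp$ and its first derivatives are $O(\rho^{N/2})$, and Proposition~\ref{gap} applies to $D$ on $W_j$. Apply the Lax-Milgram lemma in the completion of the compactly supported $2$-forms for $\norm{Du}^2+\norm{D^*u}^2$. We obtain a $2$-form $w$, smooth by ellipticity, with
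\[
\Box w=F\ \text{ on }W_j,\qquad\norm w\leq1,\qquad\norm{D^*w}\leq1.
\]
Set
\[
v=D^*w,\qquad r=F-Dv=D^*Dw,\qquad F'=F(\mu_0+\nu-v).
\]
The identities \eqref{KS} give
\begin{equation}\label{ident}
\begin{gathered}
F=F^\sharp+D\delta+\tfrac12[\delta,\delta],\qquad F'=r-[\delta,v]+\tfrac12[v,v],\\
Dr=-[\delta,F]-[F^\sharp,v],\qquad D^*r=[F^\sharp,\cdot\,]^*Dw.
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 2. Scaled estimates.}
For $s\in\{s_0,s_0+1,\dots\}$ and a center in $W^1$, take norms on the ball of radius $10$ and put
\[
m_s=|F|_s+\eps^{-n-2}h,\qquad e_s=\eps^{-1}|\delta|_{s+1}+m_s,\qquad Q_s=e_sm_{s_0}+e_{s_0}m_s.
\]
By \eqref{ell} and \eqref{first},
\begin{equation}\label{v}
|w|_{s+2}\lesssim\eps^2m_s,\qquad|v|_{s+1}+|Dw|_{s+1}\lesssim\eps m_s.
\end{equation}
Since $|\delta|_1\leq C$, the first identity in \eqref{ident} gives $|F^\sharp|_s\lesssim e_s$. The other three, together with \eqref{bil}, give
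\begin{equation}\label{quad}
|Dr|_{s-1}+|D^*r|_{s-1}+|F'-r|_s\lesssim Q_s.
\end{equation}
By \eqref{smooth}, (H2), (H3) and $h\leq e^{-j}\rho^N$, we have for $N\geq2M$
\begin{equation}\label{small}
e_{s_0}\leq C\eps^{s_0}\rho^{N/2},\qquad Q_{s_0}\leq C\eps\rho^{N/2-M}h.
\end{equation}
We take $N$ so large that $\rho^{N/2-M}$ absorbs the finitely many negative powers of $\rho$ that occur for $s=s_0$. Then \eqref{sup} shows that, on $W^1$,
\begin{equation}\label{err}
\norm{Dr}+\norm{D^*r}+\norm{F'-r}\leq C\eps.
\end{equation}

\medskip\noindent\textbf{Step 3. Decay of the remainder.}
For $k=1,2$ let $\chi_k=1-\chi(\lambda(f-c_j)-k+1)$. It vanishes outside $W^k$, equals $1$ on $W^{k+1}$, and satisfies $|d\chi_k|_g\leq C\lambda$. The function $\phi=\chi_1\eta_b$ has compact support in $W_j$. Hence
\[
\norm{\phi r}^2=(\phi^2r\,|\,F)-(D^*(\phi^2r)\,|\,v)\leq C\lambda\norm{\phi r}+C\eps.
\]
Letting $b\to\infty$, we get
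\begin{equation}\label{rL2}
\norm r_{W^2}\leq C\lambda.
\end{equation}

Now let $\beta=\chi_2e^{\tau(f-c_j)}$. Apply Proposition~\ref{gap} to $\beta\eta_br$ and let $b\to\infty$. By \eqref{rL2}, the terms containing $d\eta_b$ tend to zero. On the support of $d\chi_2$ we have $\tau(f-c_j)\leq3\tau/\lambda\leq1$. Using $|df|_g\leq C$, \eqref{change}, \eqref{err} and \eqref{rL2}, we find
\[
c_*\lambda\norm{\beta r}^2\leq C\tau^2\norm{\beta r}^2+C\lambda^4+C\eps.
\]
The norm $\norm{\beta r}$ is finite and $\tau^2/\lambda\to0$. So the first term on the right can be absorbed. With \eqref{err} we conclude that
\begin{equation}\label{agmon}
\norm{e^{\tau(f-c_j)}F'}_{W^3}\leq C\lambda^2.
\end{equation}
Next apply \eqref{ell} to $r$, with $\Box r=D(D^*r)+D^*(Dr)$. By \eqref{first}, \eqref{quad} and \eqref{rL2}, for centers in $W^3$,
\begin{equation}\label{Fprime}
|F'|_s\lesssim Q_s+\eps^{-n-2}h.
\end{equation}

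\medskip\noindent\textbf{Step 4. Passing to the next frequency.}
Define $v_j=\eta_bv$, with $b$ large depending on $j$. Then $F_{j+1}=F'$ on $\{S<b\}$.

If $b$ is large, then on every ball that meets $\{S\geq b\}$ we have $\nu=\nu^\sharp=0$ and $F=F_0$. On such a ball,
\[
F_{j+1}=F-D(\eta_bv)+\tfrac12[\eta_bv,\eta_bv].
\]
For fixed $j$, the function $h$ is bounded below by a multiple of $\rho^{N+j}$. By \eqref{flat} we may therefore assume that $|F|_s\leq h$ on these balls for all $s\leq j$. Then $m_s\leq2\eps^{-n-2}h$ there, and $|\eta_b|_{s+1}\leq C_s$. Use \eqref{v} on these balls and \eqref{Fprime} on the others. For all centers in $W_{j+1}$ and $s_0\leq s\leq j$ we get
\begin{equation}\label{new}
|F_{j+1}|_s\lesssim Q_s+\eps^{-n-2}h,\qquad\norm{v_j}_{C^{s+1}(B_j(\zeta))}\lesssim\eps^{-s}m_s.
\end{equation}

Take $s=s_0$. By \eqref{small}, $Q_{s_0}\leq Ch$. So
\[
|F_{j+1}|_{s_0}\leq C_1\rho^{-C_1}\eps^{-n-5/2}h_{j+1},
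\]
where $C_1$ does not depend on $M$, $N$ or $j$. We fix $M\geq C_1$. Then (H2) holds for $j+1$ when $j_0$ is large. The second bound in \eqref{new}, with (H2) and $h\leq e^{-j}\rho^N$, gives (H3) for $j+1$.

It remains to prove (H1). On $W_{j+1}\cap\{S\geq b\}$,
\[
|F_{j+1}|_g\leq|F|_g+|r|_g+C|d\eta_b|_g|v|_g+|[\eta_bv,\eta_bv]|_g.
\]
The last term is $\lesssim Q_{s_0}$, uniformly in $b$. By dominated convergence, $\norm{F_{j+1}-F'}_{W_{j+1}}\to0$ as $b\to\infty$. So for $b$ large, \eqref{agmon} holds for $F_{j+1}$ on $W_{j+1}$. We fix such a $b$.

The metrics of frequencies $\lambda_j$ and $\lambda_{j+1}$ differ at most by a factor $2$. Hence \eqref{change} gives
\[
\norm{F_{j+1}}_{j+1}\leq C\lambda^2e^{-j^{1/4}/4}+Ct_j\eps^{-1/2}\norm{\rho^{-1}F_{j+1}}_{W_{j+1}}.
\]
The first term is at most $\frac12$ when $j_0$ is large. The last norm is finite by \eqref{flat}, because $F_{j+1}=F_0$ on $\{S>2b\}$. We choose $t_j$ so that the second term is at most $\frac12$. This completes the induction.

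\medskip\noindent\textbf{Step 5. Convergence in $C^\infty$.}
All parameters are now fixed, and constants may depend on them. For each $m$, the factors $1+t_i/\rho$ in $e^{a_j}$ show that
\begin{equation}\label{hflat}
h_j\leq C_me^{-j}\rho^m\quad\text{on }W_j,\text{ for }j\geq j_0+m.
\end{equation}
Each $v_i$ vanishes for small $\rho$. So \eqref{new}, (H2) and \eqref{hflat} give $\norm{\nu_j}_{C^{s_0+1}(B_j(\zeta))}\leq C_m\rho^m$, uniformly in $j$. By \eqref{smooth}, for every $m$ and all large $j$,
\begin{equation}\label{eflat}
e_{s_0}\leq C_m\eps_j^{s_0}\rho^m.
\end{equation}

Fix $s$. For a large number $M'$ depending on $s$, put
\[
I_j=\sup_{\zeta\in W_j}\rho^{M'}\eps_j^{n+5}h_j^{-1}|F_j|_s,\qquad Y_j=\sup_{\zeta\in W_j}\norm{\nu_j}_{C^{s+1}(B_j(\zeta))}.
\]
These numbers are finite. Indeed, $\nu_j=0$ for large $S$, where \eqref{flat} applies, and the remaining balls lie in a compact set on which $\nu_j$ is smooth. We have
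\[
m_s\lesssim(1+I_j)\rho^{-M'}\eps_j^{-n-5}h_j,\qquad e_s\lesssim\eps_j^{-1}Y_j+m_s.
\]
As $m_{s_0}\leq e_{s_0}$, it follows that $Q_s\lesssim\eps_j^{-1}Y_jm_{s_0}+e_{s_0}m_s$. For $j\geq s$, \eqref{new} now gives
\[
|F_{j+1}|_s\lesssim(1+Y_j)\rho^{-M}\eps_j^{-n-4}h_j+e_{s_0}(1+I_j)\rho^{-M'}\eps_j^{-n-5}h_j.
\]
Recall that $h_j\lesssim\eps_j^{-1/2}h_{j+1}$. The powers of $\rho$ implicit in $\lesssim$ do not depend on $M'$. We absorb them by the choice of $M'$ in the first term, and by \eqref{eflat} in the second. Thus $I_{j+1}\leq C\eps_j^{1/2}(1+I_j+Y_j)$. Using also the second bound in \eqref{new} and \eqref{hflat}, we obtain for large $j$
\[
I_{j+1}\leq\tfrac12(1+I_j+Y_j),\qquad Y_{j+1}\leq Y_j+e^{-j/2}(1+I_j).
\]
So $\max(I_j,1+Y_j)$ grows at most by a factor $1+2e^{-j/2}$ at each step, and is bounded.

Returning to \eqref{new} and \eqref{hflat}, we see that $|\partial^\alpha v_j|\leq C_{\alpha,m}e^{-j/2}\rho^m$ on $W(c)$ for all $\alpha$, $m$ and $j$. Hence $\nu=-\sum v_j$ is smooth on $W(c)$, and all its derivatives are $O(y^m)$ for every $m$. By (H2), $F(\mu_0+\nu)=0$. Since $f$ is continuous up to $X$ and $f(x_0)=\psi(x_0)>c$, the set $W(c)$ contains all points near $x_0$ with $y>0$. Thus $\nu$ extends to a smooth flat form on $\{y\geq0\}$ near $x_0$. Theorem~\ref{tech} is proved.\qed

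\section{Appendix}
\subsection{Proof of Lemma~\ref{peaklemma}}
We use the following local theorem of Catlin \cite[Theorem 9.2]{C87}. Let $\{r'<0\}\subset\C^n$ have smooth pseudoconvex boundary near $0$, of finite $q$-type at $0$. Then there are $\sigma>0$ and a neighborhood of $0$ with the following property. For all small $\delta>0$, the part of the strip $\{-\delta<r'<0\}$ in this neighborhood carries a smooth function $u_\delta$ with $|u_\delta|\leq1$, such that any $q$ eigenvalues of $\partial\ddbar u_\delta$ have sum at least $\delta^{-2\sigma}$.

\begin{proof}
Let $\Phi$ be an approximate embedding with $\Phi(p)=0$ whose image has finite $q$-type at $0$. Use its almost analytic extension $Z$ as a system of coordinates near $p$ in $\C^n$. In these coordinates, $J_{\mu_*}$ agrees with the standard structure to infinite order at $0$. Put $r=-y$. By \eqref{psc}, for the standard structure,
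\[
\partial\ddbar r(U,\ov U)\geq-C|U||Ur|-\bigl(C|r|+\omega(|Z|^2)\bigr)|U|^2,
\]
where $\omega\geq0$ is increasing and $\omega(u)=O(u^m)$ for all $m$.

We first make the hypersurface pseudoconvex. Choose a smooth convex $\kappa$, vanishing on $(-\infty,0]$, with $\kappa'(u)\geq2\omega(u)$ for small $u>0$. For example, let $\kappa'(u)$ be the average of $2\omega(uu')$ against a smooth probability density in $u'\in[1,2]$. Set $r'=r+\kappa(|Z|^2)$. At a point with $r'=0$, and for $Ur'=0$, we have $|r|\leq\kappa'|Z|^2$ and $|Ur|\leq\kappa'|Z||U|$. Hence near $0$
\[
\partial\ddbar r'(U,\ov U)\geq(\kappa'-C\kappa'|Z|-\omega)|U|^2\geq0.
\]
The functions $r$ and $r'$ have the same Taylor series at $0$, and so the same order of contact with every complex curve through $0$. Catlin's theorem therefore applies to $r'$.

Let $V=X\cap\{|Z|^2<\delta^\sigma\}$. On $V$ we have $r'=O(\delta^m)$ for all $m$. Translate $u_\delta$ along the normal at $0$ by a small multiple of $\delta$, and mollify at a still smaller multiple of $\delta$. This gives a function $\tilde u$ near $V$ with $|\tilde u|\leq1$ and $\partial^\alpha\tilde u=O(\delta^{-|\alpha|})$. The lower bound on sums of $q$ eigenvalues is a convex condition, so $\tilde u$ retains it. Put
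\[
\psi=\tilde u+2-4\delta^{-\sigma}|Z|^2.
\]
Then $\psi(p)\geq1$, and $\psi\geq0$ implies $|Z|^2\leq\frac34\delta^\sigma$. On $V$, the Hessians of $\psi$ for $J_{\mu_*}$ and for the standard structure differ by $O(\delta^m)$ for all $m$. So any $q$ eigenvalues of $H(\psi)$ have sum at least $\delta^{-2\sigma}-C\delta^{-\sigma}$, which is positive for small $\delta$. Hence $H(\psi)$ has at most $q-1$ non-positive eigenvalues, and so does its restriction to $\mathcal N_x$.
\end{proof}

\subsection{Proof of Lemma~\ref{glue}}
Let $u$ be a germ of a smooth CR function on a smooth minimal pseudoconvex hypersurface of $\C^n$. Then $u$ extends holomorphically to the pseudoconvex side, smoothly up to the boundary. Indeed, $u=u^+-u^-$, where $u^\pm$ are holomorphic on the two sides and smooth up to the boundary \cite{AH}. By Tr\'epreau's theorem \cite{Tr}, all holomorphic functions on one of the two sides extend across the point, and this cannot be the pseudoconvex side. The extension of $u$ is unique.

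\begin{proof}
Cover $E$ by finitely many open sets $V_k\subset X$ with CR embeddings $\Phi_k:V_k\to\C^n$. Their almost analytic extensions $\tilde\Phi_k$ are $J_{\mu_*}$-holomorphic to infinite order along $V_k$. They are local diffeomorphisms and take $\{y>0\}$ to the pseudoconvex side. In what follows, maps are germs at boundary points, defined on the closed pseudoconvex side.

The CR map $\Phi_l\circ\Phi_k^{-1}$ has a holomorphic extension $G_{lk}$. It has the same Taylor series along the boundary as $\tilde\Phi_l\circ\tilde\Phi_k^{-1}$, since the two maps have the same boundary values and are holomorphic to infinite order there. In particular, $G_{lk}$ is a local diffeomorphism preserving the sides. By uniqueness, $G_{lm}\circ G_{mk}=G_{lk}$.

Choose $\phi_l\in C_0^\infty(\C^n)$ with $X\cap\operatorname{supp}\phi_l\subset V_l$ and $\sum\phi_l=1$ near $E$. At $\Phi_k(x)$, for $x\in E\cap V_k$, define
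\[
\Psi_k=\sum_{l:\,x\in V_l}(\phi_l\cdot\mathrm{id})\circ\tilde\Phi_l^{-1}\circ G_{lk}.
\]
Then $\Psi_k$ agrees with $\tilde\Phi_k^{-1}$ to infinite order along the boundary, and $\Psi_k=\Psi_m\circ G_{mk}$. So the image under $\Psi_k$ of the standard complex structure does not depend on $k$. It is integrable and agrees with $J_{\mu_*}$ to infinite order along $X$.

These germs form a section over $E$ of the sheaf of smooth almost complex structures on $\{y\geq0\}$. Since $E$ is compact, they are the germs of a single structure $J_\mu$ on a neighborhood of $E$. After shrinking this neighborhood, $F(\mu)=0$ and $\mu-\mu_*$ is flat. Take $\mu_0=\mu_*+\phi(\mu-\mu_*)$, where $\phi$ is a cut-off function supported in this neighborhood and equal to $1$ near $E$.
\end{proof}

\begin{thebibliography}{BdM}
\bibitem[Ag]{Ag} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.
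\bibitem[Ak]{Ak} T. Akahori, \emph{A new approach to the local embedding theorem of CR-structures for $n\geq4$}, Mem. Amer. Math. Soc. 67 (1987), no. 366.
\bibitem[AH]{AH} A. Andreotti and C. D. Hill, \emph{E. E. Levi convexity and the Hans Lewy problem I}, Ann. Scuola Norm. Sup. Pisa 26 (1972), 325--363.
\bibitem[AV]{AV} A. Andreotti and E. Vesentini, \emph{Carleman estimates for the Laplace-Beltrami equation on complex manifolds}, Publ. Math. IH\'ES 25 (1965), 81--130.
\bibitem[BdM]{BdM} L. Boutet de Monvel, \emph{Int\'egration des \'equations de Cauchy-Riemann induites formelles}, S\'eminaire Goulaouic-Lions-Schwartz 1974--1975, Exp. 9.
\bibitem[BH]{BH} J. Brinkschulte and C. D. Hill, \emph{Inflexible CR submanifolds}, arXiv:1611.05427.
\bibitem[C87]{C87} D. Catlin, \emph{Subelliptic estimates for the $\ddbar$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987), 131--191.
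\bibitem[C88]{C88} D. Catlin, \emph{A Newlander-Nirenberg theorem for manifolds with boundary}, Michigan Math. J. 35 (1988), 233--240.
\bibitem[C94]{C94} D. Catlin, \emph{Sufficient conditions for the extension of CR structures}, J. Geom. Anal. 4 (1994), 467--538.
\bibitem[Ch]{Ch} S. Cho, \emph{Embedding of pseudoconvex CR manifolds of Levi-forms with one degenerate eigenvalue}, Pacific J. Math. 207 (2002), 311--344.
\bibitem[CW]{CW} J. Cirici and S. O. Wilson, \emph{Almost Hermitian identities}, Mathematics 8 (2020), 1357.
\bibitem[DA]{DA} J. P. D'Angelo, \emph{Real hypersurfaces, orders of contact, and applications}, Ann. of Math. 115 (1982), 615--637.
\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. 39 (1977), 129--141.
\bibitem[GW]{GW} X. Gong and S. M. Webster, \emph{Regularity in the local CR embedding problem}, J. Geom. Anal. 22 (2012), 261--293.
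\bibitem[HL]{HL} C.-Y. Hsiao and X. Li, \emph{Morse inequalities for Fourier components of Kohn-Rossi cohomology of CR manifolds with $S^1$-action}, Math. Z. 284 (2016), 441--468.
\bibitem[Ku]{Ku} M. Kuranishi, \emph{Strongly pseudoconvex CR structures over small balls I--III}, Ann. of Math. 115 (1982), 451--500; 116 (1982), 1--64, 249--330.
\bibitem[NR]{NR} A. Nagel and J.-P. Rosay, \emph{Nonexistence of homotopy formula for $(0,1)$ forms on hypersurfaces in $\C^3$}, Duke Math. J. 58 (1989), 823--827.
\bibitem[Ni]{Ni} L. Nirenberg, \emph{On a question of Hans Lewy}, Russian Math. Surveys 29 (1974), 251--262.
\bibitem[Sl]{Sl} Z. S{\l}odkowski, \emph{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. 115 (1986), 105--130.
\bibitem[Tr]{Tr} J.-M. Tr\'epreau, \emph{Sur le prolongement holomorphe des fonctions C-R d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent. Math. 83 (1986), 583--592.
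\bibitem[We]{We} S. M. Webster, \emph{On the proof of Kuranishi's embedding theorem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 6 (1989), 183--207.
\end{thebibliography}
\end{document}
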